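\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\gA}{\mathbf{A}}
\newcommand{\gB}{\mathbf{B}}
\newcommand{\gC}{\mathbf{C}}
\newcommand{\gE}{\mathbf{E}}
\newcommand{\gG}{\mathbf{G}}
\newcommand{\gK}{\mathbf{K}}
\newcommand{\gL}{\mathbf{L}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\gN}{\mathbf{N}}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\fil}{\mathrm{fil}}
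\newcommand{\gr}{\mathrm{gr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Cobar}{\mathrm{Cobar}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\lra}{\longrightarrow}

\title{Higher-order homological stability over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gR$ be a graded $E_2$-algebra over $\bZ$ which satisfies the standard connectivity estimate and has finite type. We prove that its stable homology up to any slope $\lambda<1$ is given by a smashing localisation, which agrees with $\gR$ below a line of slope $\lambda$. It follows that an optimal slope of stability which is less than 1 has the form $\frac{k}{k+1}$ integrally and $\frac{2k}{2k+1}$ rationally. It also follows that every rational stability theorem of slope less than 1 holds integrally up to torsion of bounded exponent.

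When $\gR$ is an $E_3$-algebra we use this to construct integral Smith--Toda complexes, and so obtain integral higher-order homological stability theorems with slopes arbitrarily close to 1.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Premise}
Galatius, Kupers, and Randal-Williams \cite{GKRW2} discovered that the failure of homological stability for mapping class groups is itself stable, in a larger range. Randal-Williams \cite{RW} has shown that over a field of positive characteristic this is a general phenomenon. Every graded $E_2$-algebra satisfying some standard axioms has a hierarchy of higher-order stability theorems, with slopes tending to 1. From this hierarchy he obtains a well-behaved stable homology at each slope, and an explanation of why the slopes found in practice are $\frac12, \frac23, \frac34, \ldots$.

Most stability theorems, including that of \cite{GKRW2}, concern integral or rational homology, and here the method of \cite{RW} is not available. It produces stabilisation maps by taking $p$-th powers, so their periods grow with $p$. Moreover an example of Burklund \cite[\S 10.3]{RW} shows that over $\bQ$ there need be no non-nilpotent stabilisation maps at all. Our purpose is to establish the theory over $\bZ$ and $\bQ$ in spite of this. In doing so we find that rational stability places a strong constraint on integral torsion.

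\subsection{Context and notation}
We use the framework of \cite[\S 2]{RW}. Let $\bk$ be $\bZ$ or a field. An object $X$ of the graded derived category $\mathsf{D}(\bk)^\bZ$ has homotopy groups $\pi_{n,d}(X)=H_d(X(n))$, represented by $S^{n,d}$. We call $n$ the \emph{grading}, $d$ the \emph{degree}, and $d/n$ the \emph{slope}. The object $X$ \emph{has a slope $\lambda$ vanishing line} if for some $c$ these groups vanish whenever $d<\lambda n+c$. We write $X_\bF = X \otimes_\bk \bF$.

Throughout, $\gR$ is an $E_2$-algebra in $\mathsf{D}(\bk)^\bZ$ satisfying the following axioms.
\begin{enumerate}
\item[(C)] $\pi_{n,d}(\gR)=0$ if $n<0$ or $d<0$, and the unit $\bk \to \gR(0)$ is an equivalence.
\item[(SCE)] $\pi_{n,d}(\bk\otimes_\gR \bk)=0$ if $d<n$.
\item[(F)] Each $\pi_{n,n}(\bk\otimes_\gR\bk)$ is a finitely-generated $\bk$-module.
\end{enumerate}
These are the axioms of \cite{RW}, except that there the unit is only required to be an isomorphism on $\pi_{0,0}$. The basic examples are $\gR=\bigoplus_n C_*(G_n;\bk)$ for suitable groups $G_n$, with $G_0$ trivial. In that case $\pi_{n,d}(\gR/\sigma)=H_d(G_n,G_{n-1};\bk)$, where $\sigma \in \pi_{1,0}(\gR)$ is the class of a point.

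An $\gR$-module is \emph{finite} if it lies in the thick subcategory generated by the $S^{n,d}\otimes\gR$. A \emph{Smith--Toda complex} $\gR/(\alpha_1,\ldots,\alpha_r)$ is the iterated cofibre of module maps
\[\alpha_i : S^{n_i,d_i}\otimes \gR/(\alpha_1,\ldots,\alpha_{i-1})\lra \gR/(\alpha_1,\ldots,\alpha_{i-1}), \qquad n_i>0.\]
A higher-order stability theorem is a vanishing line for such a module.

Put $\lambda_m := \frac{m-1}{m}$ for $m \geq 1$. If $\bk$ is $\bZ$ or has positive characteristic then we call all of the $\lambda_m$ \emph{critical slopes} for $\bk$. If $\bk$ is a field of characteristic zero then the critical slopes are the $\lambda_m$ with $m$ odd, that is, $0,\frac23,\frac45,\frac67,\ldots$.

\subsection{An integral higher-order homological stability theorem}

\begin{MainThm}\label{thm:A}
Let $\bk$ be $\bZ$ or a field of characteristic zero. Suppose that $\gR$ is an $E_3$-algebra, or just that $\gR\otimes_\bZ\bQ$ is equivalent as an $E_1$-algebra to a commutative dga. Then for each $\lambda<1$ there is a Smith--Toda complex $\gR/(\alpha_1,\ldots,\alpha_r)$ such that:
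\begin{enumerate}[(i)]
\item the slopes of the $\alpha_i$ are non-decreasing, less than $\lambda$, and of the form $\lambda_m$;
\item $\gR/(\alpha_1,\ldots,\alpha_r)$ has a slope $\lambda$ vanishing line.
\end{enumerate}
\end{MainThm}

This applies, for instance, to the integral homology of general linear groups over finite fields and number rings \cite[\S 11.3]{RW}. By base change a single complex serves for all coefficients.

\begin{rem}\mbox{}
\begin{enumerate}[(i)]
\item The $\alpha_i$ may be nilpotent, and by Burklund's example this cannot be avoided. Nor can one reach $\lambda=1$, by \cite[\S 10.2]{RW}.
\item We do not know whether Theorem \ref{thm:A} holds for all $E_2$-algebras. The extra hypothesis is needed only for the rational construction of Section \ref{sec:rational}. The two theorems which follow do not need it, so they also apply to mapping class groups.
\end{enumerate}
\end{rem}

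\subsection{Stable homology}
Following \cite[\S 4.5]{RW}, let $L_\mu$ denote Bousfield localisation of $\gR$-modules away from all modules with a slope $\mu$ vanishing line. One thinks of $L_\mu(\gM)$ as the stable homology of $\gM$ up to slope $\mu$.

\begin{MainThm}\label{thm:B}
Let $\lambda'<\lambda$ be consecutive critical slopes for $\bk$. There is a cofibre sequence of $\gR$-modules $\gC\to\gR\to\gL$ and a constant $\kappa$ such that:
\begin{enumerate}[(i)]
\item For each $\mu\in[\lambda',\lambda]$ we have $\pi_{n,d}(\gC)=0$ when $d<\mu n-\kappa$.
\item For each $\mu\in(\lambda',\lambda]$ the localisation $L_\mu$ is given by $\gM\to\gL\otimes_\gR\gM$.
\item If $\bk=\bZ$ and $\bF$ is a field, then for these $\mu$ the localisation $L_\mu$ of $\gR_\bF$-modules is given by tensoring with $\gL_\bF$.
\end{enumerate}
\end{MainThm}

The constant $\kappa$ is explicit, and is given in \eqref{eq:kappa}. It depends only on finitely many of the $E_2$-homology groups of $\gR$. Under the hypothesis of Theorem \ref{thm:A}, $L_\mu$ also agrees with the finite localisation $L^f_\mu$ of \cite[\S 3]{RW}; see Corollary \ref{cor:telescope}.

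\subsection{Quantisation and bounded torsion}

\begin{MainThm}\label{thm:C}
Let $\gM$ be a finite $\gR$-module.
\begin{enumerate}[(i)]
\item Let $\lambda'<\lambda$ be consecutive critical slopes for $\bk$. If $\gM$ has a vanishing line of some slope $>\lambda'$ then it has one of slope $\lambda$. More precisely, if $c$ is such that $\pi_{n,d}(\bk\otimes_\gR\gM)=0$ for $d<\lambda n+c$, then $\pi_{n,d}(\gM)=0$ for $d<\lambda n+c-\kappa$.
\item Let $\bk=\bZ$ and $\lambda<1$, and let $\Lambda$ be a subring of $\bQ$. If $\gM\otimes\Lambda$ has a slope $\lambda$ vanishing line, then there are an integer $e$ which is invertible in $\Lambda$ and a constant $c$ such that
\[e\cdot\pi_{n,d}(\gM)=0 \quad\text{for all } d<\lambda n+c.\]
\item Let $\bk=\bZ$ and $\lambda<1$. If $\gM_\bF$ has a slope $\lambda$ vanishing line for every prime field $\bF$, then so does $\gM$. No uniformity in $\bF$ is assumed.
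\end{enumerate}
\end{MainThm}

Thus rational stability of any slope $>\frac23$ improves to slope $\frac45$, of any slope $>\frac45$ to slope $\frac67$, and so on. It then holds with the same slope after inverting finitely many primes, and at each remaining prime the failure has bounded exponent. Over $\bZ$ and $\bQ$ no critical slope can be omitted, as the free $E_\infty$-algebras on $S^{m,m-1}$ show.

\begin{example}
The groups $\mathrm{GL}_n(\bZ)$ have stability of slope 1 with $\bZ[\frac12]$-coefficients \cite{KMP}, whereas Wang \cite{Wang} has shown that the optimal integral slope is $\frac23$. So for $\frac23<\lambda<1$ and any $c$, infinitely many of the groups
\[H_d(\mathrm{GL}_n(\bZ),\mathrm{GL}_{n-1}(\bZ);\bZ),\qquad d<\lambda n+c,\]
are non-zero. By Theorem \ref{thm:C} (ii), for a suitable $c$ one power of 2 annihilates them all.
\end{example}

\begin{example}
The integer $e$ must be allowed to depend on $\lambda$. For the braid groups $\gR/\sigma$ has finite-dimensional rational homotopy, but for each prime $p$ it has $p$-torsion along a line of slope $\frac{p-1}{p}$; see \cite[\S 11.1]{RW}.
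\end{example}

\subsection{The method}
Over a field of positive characteristic, Theorems \ref{thm:B} and \ref{thm:C} (i) are due to Randal-Williams \cite[\S\S 4--5]{RW}, apart from the value of $\kappa$. He deduces them from the existence of Smith--Toda complexes. We argue in the opposite order.

The associated graded of $\gR$ is a free $E_2$-algebra. Its polynomial generators of low slope need not lift to $\gR$, even after taking powers, but the local cohomology which they define does lift. This gives $\gC$. To recognise $\gC$ we prove a Nakayama lemma for modules which may be unbounded below, but have a vanishing line of non-critical slope. Theorems \ref{thm:B} and \ref{thm:C} follow. Finally we construct rational Smith--Toda complexes by hand, and use the bound on torsion to correct them at finitely many primes.

\section{Foundations}

\subsection{Connectivity}
For $X\in\mathsf{D}(\bk)^\bZ$ put
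\[c_\mu(X):=\inf\{d-\mu n \mid \pi_{n,d}(X)\neq 0\}.\]
Then $X$ has a slope $\mu$ vanishing line if and only if $c_\mu(X)>-\infty$, and $X\simeq 0$ if and only if $c_\mu(X)=\infty$. We have $c_\mu(X\otimes Y)\geq c_\mu(X)+c_\mu(Y)$.

\begin{lem}\label{lem:cells}
Let $\gA$ be an $E_1$-algebra with $\gA(0)\simeq\bk$ and $\gA(n)\simeq 0$ for $n<0$, and let $\gN$ be a left $\gA$-module with $\gN(n)\simeq0$ for $n\ll0$. Then $\gN$ has an exhaustive ascending filtration, starting from zero, whose quotients are the free modules $\gA\otimes(\bk\otimes_\gA\gN)(j)$. The same holds for right modules, and in filtered objects.
\end{lem}
\begin{proof}
Suppose that $\gN$ vanishes in gradings $<j$. Then $\gN(j)\simeq(\bk\otimes_\gA\gN)(j)$, and the cofibre $\gN'$ of $\gA\otimes\gN(j)\to\gN$ vanishes in gradings $\leq j$. The map $\bk\otimes_\gA\gN\to\bk\otimes_\gA\gN'$ is an equivalence in gradings $>j$. Iterating gives a sequence $\gN\to\gN'\to\gN''\to\cdots$ with trivial colimit. Filter $\gN$ by the fibres of the maps to its terms.
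\end{proof}

For such an $\gN$ and any right $\gA$-module $X$ it follows that
\begin{equation}\label{eq:cells}
c_\mu(X\otimes_\gA\gN)\geq c_\mu(X)+c_\mu(\bk\otimes_\gA\gN),
\end{equation}
and likewise with the sides exchanged. Apply this to $\gA=\gR\otimes\gR^{\mathrm{op}}$ and $\gN=\gR$, for which $\bk\otimes_\gA\gN\simeq\bk\otimes_\gR\bk$. By (SCE) we obtain, for arbitrary $\gR$-modules $X$ and $Y$,
\begin{equation}\label{eq:tensor}
c_\mu(X\otimes_\gR Y)\geq c_\mu(X)+c_\mu(Y) \qquad\text{when } \mu\leq1.
\end{equation}

If $\gM$ is finite then $\End_\gR(\gM)$ lies in the thick subcategory generated by the shifts of $\gM$. So if $\gM$ has a slope $\mu$ vanishing line then $\End_\gR(\gM)$ has one too, and every self-map of $\gM$ of positive grading and slope $<\mu$ is nilpotent.

\subsection{The canonical multiplicative filtration}\label{sec:filtration}
Filtrations are ascending, and filtered objects have homotopy groups $\pi_{n,d,f}$, where $f$ is the filtration. The map $\tau: S^{0,0,1}\to S^{0,0,0}$ raises filtration. Its cofibre $C\tau$ is a commutative algebra, and $C\tau\otimes-$ is the associated graded.

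Let $\fil\,\gR$ be the canonical multiplicative filtration \cite[\S 2.7.2]{RW}. It is a complete filtered $E_2$-algebra with colimit $\gR$, and
\[\gG:=C\tau\otimes\fil\,\gR\]
is the free $E_2$-algebra on the derived indecomposables $Q$ of $\gR$, placed in filtration $-1$. The object $\Sigma^2Q$ is the reduced bar construction of the algebra $\bk\otimes_\gR\bk$. So by our axioms $\pi_{n,d}(Q)$ vanishes if $n<1$ or $d<n-1$, and $\pi_{n,n-1}(Q)$ is finitely-generated, being a quotient of $\pi_{n,n}(\bk\otimes_\gR\bk)$.

Let $\bF$ be $\bk$ if this is a field, and any prime field if $\bk=\bZ$. By the work of F.~Cohen (\cite[Chapter III]{CLM}; see also \cite[\S 16]{GKRW1} and \cite[\S 5.1]{RW}), $\pi_{*,*,*}(\gG_\bF)$ is a free graded-commutative algebra. Its generators satisfy $n\geq1$ and $-n\leq f\leq-1$. Those with $d<n$ are finite in number in each grading, and are as follows:
\begin{enumerate}[(a)]
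\item the basic Lie words $\ell$ in a basis of $\bigoplus_n\pi_{n,n-1}(Q)\otimes\bF$, which have $d=n-1$;
\item in characteristic $p$, the classes $\xi^i\ell$ with $i\geq1$, which have $d=n-1$;
\item in odd characteristic $p$, the classes $\zeta\xi^i\ell$ with $i\geq0$, which have $d=n-2$ and $n$ even.
\end{enumerate}
The operations $\xi$ and $\zeta$ multiply the grading by $p$, and for $p$ odd are applied only to classes of odd degree. A generator is polynomial if it has even degree or $p=2$, and is exterior otherwise. So each generator with $d<n$ has slope $\lambda_m$ for some $m$, and for a polynomial generator this slope is critical for $\bF$.

\subsection{Local cohomology}\label{sec:localcoh}
We recall a standard construction \cite{GM, BIK}. For homogeneous $x\in\pi_{*,*,*}(\gG)$ let $\Gamma_x$ be the fibre of $\gG\to x^{-1}\gG$. For a sequence $\underline{x}=(x_1,\ldots,x_r)$ put
\[\Gamma_{\underline{x}}:=\Gamma_{x_1}\otimes_\gG\cdots\otimes_\gG\Gamma_{x_r},\qquad \gK_{\underline{x}}:=\gG/x_1\otimes_\gG\cdots\otimes_\gG\gG/x_r.\]
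The localising subcategory generated by the shifts of $\gK_{\underline{x}}$ consists of the $\gG$-modules on whose homotopy groups each $x_i$ acts locally nilpotently. The map $\Gamma_{\underline{x}}\to\gG$ is the colocalisation onto this subcategory. In particular it depends only on the radical of the ideal $(x_1,\ldots,x_r)$. Its formation commutes with $-\otimes\bF$.

\section{A Nakayama lemma}

If an $\gR$-module $\gN$ is bounded below in grading, then $\bk\otimes_\gR\gN\simeq0$ implies $\gN\simeq0$. Without that assumption this fails, for example for $\sigma^{-1}\gR$. We show that a module with a vanishing line can be a counterexample only at a critical slope.

\begin{thm}\label{thm:Nakayama}
Let $0\leq\mu<1$ be a slope which is not critical for $\bk$. If $\gN$ is an $\gR$-module with a slope $\mu$ vanishing line and $\bk\otimes_\gR\gN\simeq0$, then $\gN\simeq0$.
\end{thm}

The case $\bk=\bZ$ follows from that of fields. The axioms and hypotheses pass to $\gR_\bF$ and $\gN_\bF$ for each prime field $\bF$, and $\gN\simeq0$ if all the $\gN_\bF$ are trivial. So for the rest of this section $\bk$ is a field.

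Let $\Delta:=\bigoplus_n\pi_{n,n}(\bk\otimes_\gR\bk)$ be the stability Hopf algebra \cite[\S 8]{RW}. It is a connected graded Hopf algebra of finite type, with the Koszul sign rule, and need be neither commutative nor cocommutative. We will pass from $\Delta$ to $\bk$ one generator at a time, as in the vanishing theorems of Anderson--Davis \cite{AD} and Miller--Wilkerson \cite{MW} for the Steenrod algebra.

\subsection{Chains of Hopf subalgebras}
All Hopf subalgebras are graded, and $A^+$ denotes the augmentation ideal of $A$. Call an inclusion $A\subsetneq B$ of Hopf subalgebras of $\Delta$ \emph{minimal} if there is no Hopf subalgebra strictly between them. The next two lemmas are a form of the structure theory of Kharchenko \cite{Kh}, Zhou--Shen--Lu \cite{ZSL}, and Li--Zhou \cite{LZ}. We need it with signs and in all characteristics, so we give a direct proof.

\begin{lem}\label{lem:minimal}
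If $A\subsetneq B$ is minimal then $B\otimes_A\bk$ is isomorphic as a coalgebra to $\bk[y]/(y^h)$, with $y$ primitive of some grading $m$. Here $h=2$ if $m$ is odd. If $m$ is even then $h=p$ in characteristic $p$, and $h=\infty$ in characteristic zero.
\end{lem}
\begin{proof}
Write $\psi$ for the coproduct. Let $y\in B\setminus A$ be homogeneous of least grading $m$. Then $\psi(y)=Y+\omega$, where $Y=y\otimes1+1\otimes y$ and $\omega\in A^+\otimes A^+$. Hence $A$ and $y$ generate a Hopf subalgebra, which must be $B$. We also have:
\begin{enumerate}
\item[($*$)] If $z\in B$ has grading $>m$ and $\psi(z)-z\otimes1-1\otimes z\in A^+\otimes A^+$, then $z\in A$.
\end{enumerate}
Indeed $A$ and $z$ generate a Hopf subalgebra which does not contain $y$.

We claim that the graded commutator $[y,a]$ lies in $A^+$ for all $a\in A^+$, and use induction on the grading of $a$. Writing $\sum a'\otimes a''$ for the reduced coproduct of $a$, the reduced coproduct of $[y,a]$ is
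\[\textstyle\sum\big([y,a']\otimes a''\pm a'\otimes[y,a'']\big)+[\omega,\psi(a)].\]
This lies in $A^+\otimes A^+$ by induction, so $(*)$ applies. It follows that $B=\sum_iy^iA$, and that $[Y,-]$ preserves $A^+\otimes A^+$.

If $h<\infty$ then $Y^h=y^h\otimes1+1\otimes y^h$. Furthermore $(Y+\omega)^h-Y^h-\omega^h$ is a linear combination of iterated commutators of $Y$ and $\omega$, directly for $h=2$ and by Jacobson's formula for $h=p$. So $(*)$ gives $y^h\in A^+$.

Thus $B\otimes_A\bk$ is spanned by the $y^i$ with $i<h$. In the expansion of $(Y+\omega)^i$ we may move each $\omega$ to the right, so every term other than $Y^i$ lies in $(B\otimes B)(A^+\otimes A^+)$. We therefore have a surjection of coalgebras $\bk[y]/(y^h)\to B\otimes_A\bk$. The primitives of the source are spanned by $y$. Its image is non-zero, because $BA^+$ and $A$ agree in grading $m$. A map of connected coalgebras which is injective on primitives is injective.
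\end{proof}

\begin{lem}\label{lem:chain}
For each $W$ there is a finite chain of Hopf subalgebras from $\bk$ to $\Delta$ in which each inclusion is either minimal or an equality in gradings $\leq W$.
\end{lem}
\begin{proof}
By Zorn's lemma there is a maximal chain of Hopf subalgebras. It contains $\bk$ and $\Delta$, and is closed under unions and intersections. The function $A\mapsto\dim A_{\leq W}$ is monotone and takes finitely many values, so it divides the chain into finitely many intervals. Each interval has a least and a greatest member, and these agree in gradings $\leq W$. By maximality of the chain, the inclusion of the greatest member of one interval into the least member of the next is minimal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Nakayama}}
Say that a map $\gA\to\gB$ of algebras as in Lemma \ref{lem:cells} is \emph{detecting} if $c_\mu(\gB\otimes_\gA\gN)$ is finite for every $\gA$-module $\gN$ with $c_\mu(\gN)$ finite. Detecting maps are closed under composition, and we must show that $\gR\to\bk$ is detecting. A sufficient condition for $\gA\to\gB$ to be detecting is
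\begin{equation}\label{eq:high}
c_\mu\big(\mathrm{cofib}(\bk\to\gB\otimes_\gA\bk)\big)>1.
\end{equation}
For then, by \eqref{eq:cells}, the fibre of $\gN\to\gB\otimes_\gA\gN$ has strictly larger $c_\mu$ than $\gN$, and so $c_\mu(\gB\otimes_\gA\gN)=c_\mu(\gN)$.

There is a map $\gR\to\rr:=\Cobar(\Delta)$. By \cite[Theorem 8.2 (ii)]{RW} the homotopy of $\rr\otimes_\gR\bk$ consists of $\bk$ in bidegree $(0,0)$, and of groups in bidegrees with $n\geq1$ and $d\geq n+1$. So this map satisfies \eqref{eq:high}.

For a Hopf subalgebra $A \subseteq \Delta$, let $\Delta_A:=\Delta\otimes_A\bk$ be the quotient coalgebra, with its elements of grading $n$ placed in bidegree $(n,n)$. Let $\rr_A:=\Cobar(\Delta_A)$, an $E_1$-algebra. Then $\rr_\bk=\rr$ and $\rr_\Delta=\bk$. Choose $W$ with $W(1-\mu)>1$. It remains to show that $\rr_A\to\rr_B$ is detecting for each step $A\subseteq B$ in the chain of Lemma \ref{lem:chain}.

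Put $P:=B\otimes_A\bk$. By \cite[Theorem 4.4]{MM} we have $\Delta\cong\Delta_B\otimes B$ as left $\Delta_B$-comodules and right $B$-modules. Thus $P$ is a subcoalgebra of $\Delta_A$, and $\Delta_A\cong\Delta_B\otimes P$ is a cofree $\Delta_B$-comodule with primitives $P$. Hence
\begin{equation}\label{eq:P}
\pi_{*,*}(\rr_B\otimes_{\rr_A}\bk)\cong\mathrm{Cotor}_{\Delta_B}(\bk,\Delta_A)\cong P.
\end{equation}
So $\rr_B\otimes_{\rr_A}-$ preserves slope $\mu$ vanishing lines, by \eqref{eq:cells}. If $A$ and $B$ agree in gradings $\leq W$, then \eqref{eq:high} holds and we are done.

Suppose then that $A\subsetneq B$ is minimal. A right $\Delta_A$-comodule $V$ has a one-sided cobar construction $\Omega(V)$. This is a right $\rr_A$-module with $\Omega(V)\otimes_{\rr_A}\bk\simeq V$. The counit of $P$ is a map of $\Delta_B$-comodules, so it induces a map $\Omega(P)\to\rr_B$. By \eqref{eq:P} this becomes an equivalence on applying $-\otimes_{\rr_A}\bk$, so by Lemma \ref{lem:cells} it is an equivalence.

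Let $\gN$ be an $\rr_A$-module with $c_\mu(\gN)$ finite, and put $\Phi(V):=\Omega(V)\otimes_{\rr_A}\gN$. This functor takes short exact sequences to cofibre sequences. We have $\Phi(\bk)\simeq\gN$ and $\Phi(P)\simeq\rr_B\otimes_{\rr_A}\gN$. Suppose for a contradiction that $\Phi(P)\simeq0$. By Lemma \ref{lem:minimal} there are three cases.
\begin{enumerate}[(i)]
\item If $h=\infty$ then the exact sequence
\[0\lra\bk\lra P\xrightarrow{\ \partial/\partial y\ }S^{m,m}\otimes P\lra0\]
gives $\gN\simeq0$.
\item If $h=2$ then $0\to\bk\to P\to S^{m,m}\to0$ gives $\gN\simeq S^{m,m-1}\otimes\gN$.
\item If $h=p$ is odd then the exact sequence
\[0\lra\bk\lra P\xrightarrow{\ \partial/\partial y\ }S^{m,m}\otimes P\lra S^{pm,pm}\lra0\]
gives $\gN\simeq S^{pm,pm-2}\otimes\gN$.
\end{enumerate}
The first case contradicts the finiteness of $c_\mu(\gN)$. In the other two, comparing $c_\mu$ of the two sides gives $\mu=\lambda_m$ or $\mu=\lambda_{pm/2}$ respectively. In characteristic zero (iii) does not occur, and (ii) occurs only for $m$ odd. So $\mu$ is critical, which is a contradiction. \qed

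\section{Stable homology is a smashing localisation}

Fix consecutive critical slopes $\lambda'<\lambda=\lambda_m$. Let $\bF$ be as in Section \ref{sec:filtration}, and call a generator of $\pi_{*,*,*}(\gG_\bF)$ \emph{low} if its slope is less than $\lambda$. A low polynomial generator has slope at most $\lambda'$. A low generator has grading less than $2m$, so it can involve $\xi$ or $\zeta$ only if $p<2m$. The number of low generators is therefore bounded independently of $\bF$, and we put
\begin{equation}\label{eq:kappa}
\kappa:=1+\max_\bF\#\{\text{low generators of }\pi_{*,*,*}(\gG_\bF)\}.
\end{equation}

\subsection{The associated graded}

\begin{lem}\label{lem:parameters}
There is a finite sequence $\underline{x}$ of homogeneous elements of $\pi_{*,*,*}(\gG)$ such that, for every $\bF$, the ideal which it generates in $\pi_{*,*,*}(\gG_\bF)$ has the same radical as the ideal generated by the low polynomial generators.
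\end{lem}
\begin{proof}
If $\bk$ is a field then take those generators. Let $\bk=\bZ$. Any class of positive grading and slope $<\lambda$ lies in the ideal generated by the low generators, and the exterior ones are nilpotent. It therefore suffices to find finitely many integral classes of this kind whose reductions span a power of each low polynomial generator, for each $\bF$.

For generators of type (a), take all Lie monomials of grading $<m$ in a finite generating set of $\bigoplus_{n<m}\pi_{n,n-1}(Q)$. In particular each $\ell$ has trivial Bockstein. Only finitely many generators at finitely many primes remain. For these we use the following formulas of \cite[Theorem III.1.3]{CLM}:
\begin{align*}
\beta\xi z&=\zeta z+\ad^{p-1}(z)(\beta z), & [w,\zeta z]&=0 &&\text{for $p$ odd},\\
\beta\xi z&=\deg(z)\,z^2+[z,\beta z], & [w,z^2]&=0&&\text{for }p=2.
\end{align*}
By induction on $i$, all brackets with $\beta\xi^i\ell$ vanish. Thus $\zeta\xi^i\ell=\beta\xi^{i+1}\ell$ for $p$ odd. For $p=2$ and $i\geq1$ the class $\xi^i\ell$ has odd degree, so $(\xi^i\ell)^2=\beta\xi^{i+1}\ell$. A class in the image of $\beta$ is the reduction of an integral class.
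\end{proof}

Fix such an $\underline{x}$. For $\mu\in[\lambda',\lambda]$ and $0\leq\epsilon\leq\lambda-\mu$ put
\[v(n,d,f):=d-\mu n+\epsilon f.\]

\begin{lem}\label{lem:grestimate}
$\pi_{n,d,f}(\Gamma_{\underline{x}})=0$ whenever $v(n,d,f)<-\kappa$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:parameters}, $(\Gamma_{\underline{x}})_\bF$ is the local cohomology of $\gG_\bF$ at its low polynomial generators $y_1,\ldots,y_s$. Its homotopy therefore has as a basis the classes
\[\Sigma^{-s}\,y_1^{-a_1}\cdots y_s^{-a_s}\cdot z\cdot w, \qquad a_i\geq1,\]
where $z$ is a product of distinct low exterior generators and $w$ is a monomial in the generators which are not low.

Each $y_i$ has slope at most $\mu$ and negative filtration, so $v(y_i^{-1})\geq0$. Every generator has $f\geq-n$, and so has $v\geq d-\lambda n$. This is non-negative if the generator is not low, and is at least $-1$ for a low exterior generator, since then $d=n-1$. Hence each basis element has $v\geq1-\kappa$.

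This finishes the proof over a field. Over $\bZ$, use that a complex $X$ is $(d-1)$-connective if $X_\bF$ is $d$-connective for every prime field $\bF$: in degrees $<d-1$ its homology is both torsion and torsion-free.
\end{proof}

\subsection{Lifting local cohomology}

\begin{prop}\label{prop:C}
There is a map of $\gR$-modules $\gC\to\gR$ such that $c_\mu(\gC)\geq-\kappa$ for all $\mu\in[\lambda',\lambda]$, and such that $\bk\otimes_\gR\gC\to\bk$ is an equivalence.
\end{prop}
\begin{proof}
Regard $\gK=\gK_{\underline{x}}$ as a $\fil\,\gR$-module. Let $U\to\fil\,\gR$ be the colocalisation onto the localising subcategory generated by the shifts of $\gK$, and let $U'$ be its cofibre.

We first show that $C\tau\otimes U\to\gG$ is equivalent to $\Gamma_{\underline{x}}\to\gG$. The $C\tau$-bimodule $C\tau\otimes C\tau$ is an extension of two shifts of $C\tau$, so the induced $\gG$-module $C\tau\otimes\gK$ is an extension of two shifts of $\gK$. Therefore $C\tau\otimes U$ lies in the localising subcategory of $\gG$-modules generated by the shifts of $\gK$. On the other hand, the bar resolution expresses the $\gG$-module $\gK$ as a colimit of induced modules $C\tau\otimes(C\tau^{\otimes j}\otimes\gK)$. No shift of these has a non-zero map to $C\tau\otimes U'$, because as a $\fil\,\gR$-module $C\tau\otimes U'$ is right orthogonal to all shifts of $\gK$. So it is also right orthogonal to them as a $\gG$-module. The claim follows from Section \ref{sec:localcoh}.

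Let $\widehat U:=\lim_sU/\tau^s$ be the completion, which has the same associated graded as $U$. As $\fil\,\gR$ is complete there is a map $\widehat U\to\fil\,\gR$, and we define $\gC\to\gR$ to be its colimit.

The complex $\fil_f\widehat U(n)$ is the limit of a tower whose layers are the $\gr_{f'}\widehat U(n)$ with $f'\leq f$. If all layers of a tower are $d$-connective then so is its limit, since the tower is surjective on $\pi_d$. As $v$ is non-decreasing in $f$, Lemma \ref{lem:grestimate} gives
\begin{equation}\label{eq:filestimate}
\pi_{n,d,f}(\widehat U)=0\quad\text{whenever } v(n,d,f)<-\kappa.
\end{equation}
Taking $\epsilon=0$ and passing to the colimit shows that $c_\mu(\gC)\geq-\kappa$.

The map $\bk\otimes_{\fil\,\gR}\widehat U\to\bk$ is an equivalence on associated graded, as the elements of $\underline{x}$ act trivially on $\bk$. It remains to see that its source is complete, for it is then an equivalence and we may pass to colimits.

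By Lemma \ref{lem:cells} the source has an exhaustive filtration with quotients $T(j)\otimes\widehat U$, where $T=\bk\otimes_{\fil\,\gR}\bk$. The filtration of each $\gR(n)$ is finite, since it is complete and has finitely many non-trivial layers. Hence so is that of $T(j)$. Its associated graded is the part of grading $j$ of the tensor algebra on $\Sigma Q$. There we have $d\geq j$ and $f\geq-j$, so $v\geq0$. Thus \eqref{eq:filestimate} also holds for $\bk\otimes_{\fil\,\gR}\widehat U$. Now take $\mu<\lambda$ and $\epsilon>0$. We find that for fixed $(n,d)$ the homotopy groups of this object vanish for $f\ll0$, so it is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Let $\gL$ be the cofibre of $\gC\to\gR$, so that $\bk\otimes_\gR\gL\simeq0$. Part (i) is contained in Proposition \ref{prop:C}. We claim that
\begin{equation}\label{eq:kills}
\gL\otimes_\gR\gN\simeq0\simeq\gN\otimes_\gR\gL\quad\text{if $\gN$ has a vanishing line of slope $\mu>\lambda'$}.
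\end{equation}
Such an $\gN$ is the colimit of its submodules $\gN_{\geq w}$, consisting of the gradings $\geq w$, and these have vanishing lines of every slope $\leq\mu$. So we may suppose that $\mu$ lies in $(\lambda',\lambda)$ and is not critical. By \eqref{eq:tensor} the module $\gC\otimes_\gR\gN$ has a slope $\mu$ vanishing line, and hence so does $\gL\otimes_\gR\gN$. The functor $\bk\otimes_\gR-$ is monoidal, so it annihilates $\gL\otimes_\gR\gN$. Now apply Theorem \ref{thm:Nakayama}. The other side is the same.

Taking $\gN=\gC$ shows that both natural maps $\gL\to\gL\otimes_\gR\gL$ are equivalences, so $\gL\otimes_\gR-$ is a localisation functor. Let $\mu\in(\lambda',\lambda]$. By \eqref{eq:kills} the kernel of this functor contains all modules with a slope $\mu$ vanishing line. Conversely, a module $\gM$ in the kernel is equivalent to $\gC\otimes_\gR\gM$. It therefore lies in the localising subcategory generated by the shifts of $\gC$, which have slope $\mu$ vanishing lines. This proves (ii).

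We used only the two properties in Proposition \ref{prop:C}. They are inherited by $\gC_\bF\to\gR_\bF$, which proves (iii). \qed

\subsection{Proof of Theorem \ref{thm:C}}
For (i), we have $\gM\simeq\gC\otimes_\gR\gM$ by \eqref{eq:kills}. Then \eqref{eq:cells} gives $c_\lambda(\gM)\geq c_\lambda(\bk\otimes_\gR\gM)-\kappa$.

For (ii) and (iii) we may suppose that $\lambda>0$. Take the $\gC$ and $\gL$ associated to the interval between consecutive critical slopes which contains $\lambda$, closed on the right. As $\gM$ is finite, $\gC\otimes_\gR\gM$ has a slope $\lambda$ vanishing line.

In (ii), applying \eqref{eq:kills} to the $\gR$-module $\gM\otimes\Lambda$ gives $(\gL\otimes_\gR\gM)\otimes\Lambda\simeq0$. As $\gM$ is compact, the map $\gM\to\gL\otimes_\gR\gM$ is then annihilated by an integer $e$ which is invertible in $\Lambda$. Thus $e\cdot\pi_{n,d}(\gM)$ lies in the image of $\pi_{n,d}(\gC\otimes_\gR\gM)$, which vanishes in the required range.

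In (iii) we similarly have $(\gL\otimes_\gR\gM)_\bF\simeq0$ for every prime field $\bF$. So $\gL\otimes_\gR\gM\simeq0$, and $\gM\simeq\gC\otimes_\gR\gM$. \qed

\section{Existence of Smith--Toda complexes in characteristic zero}\label{sec:rational}

Let $\bk$ be a field of characteristic zero. Fresse and Willwacher \cite[Theorem D]{FW} prove that, rationally, the map of operads $E_1\to E_3$ factors up to homotopy through the commutative operad. So the underlying $E_1$-algebra of an $E_3$-algebra over $\bk$ is equivalent to that of a commutative dga (cdga). Modules, Smith--Toda complexes, and our axioms depend only on the underlying $E_1$-algebra, so we may work with cdga's.

If $x$ is a cycle of even degree in a cdga $\gA$, then the cofibre of multiplication by $x$ is the cdga $\gA\otimes\Lambda[z]$ with $\partial z=x$. We say that this is obtained by \emph{killing} $x$. The following proves Theorem \ref{thm:A} over $\bk$.

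\begin{prop}\label{prop:rational}
Let $\gA$ be a cdga satisfying (C), (SCE), and (F). There is a sequence of cdga's $\gA=\gA_1\to\gA_2\to\cdots$ such that $\gA_m$ has a slope $\lambda_m$ vanishing line, and $\gA_{m+1}$ is obtained from $\gA_m$, up to equivalence, by successively killing finitely many cycles of even degree, positive grading, and slope $\lambda_m$.
\end{prop}

One would like to kill the polynomial generators of a minimal model, but they need not be cycles. We therefore also kill quadratic classes, enough to make a certain Lie algebra free in a range. This removes the obstructions.

\subsection{Minimal models}
By (C), $\gA$ has a minimal model $(\Sym(V),\partial)$ with $V$ in positive gradings, and we replace $\gA$ by this model. Say that bidegree $(n,d)$ has \emph{defect} $n-d$. The differential raises the defect by 1, and we write $H^j_n$ for homology in defect $j$ and grading $n$.

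We have $\bk\otimes_\gA\bk\simeq\Sym(\Sigma V)$. So (SCE) and (F) say that $V=V^1\oplus V^{\leq0}$, where superscripts denote defect, and that $V^1$ is finite-dimensional in each grading. The elements of $V^1$ are polynomial generators in odd gradings, and exterior generators in even gradings.

Let $J$ be the ideal generated by $V^{\leq0}$. A decomposable monomial in $V^1$ has defect at least 2, so it cannot occur in $\partial V^{\leq0}$. Thus $J$ is a differential ideal, and $\bar\gA:=\gA/J=\Sym(V^1)$ is a cdga with quadratic differential.

\begin{lem}\label{lem:lift}
If $H^i_n(\bar\gA)=0$ for all $i>j$ and $n<w$, then $H^j_w(\gA)\to H^j_w(\bar\gA)$ is surjective.
\end{lem}
\begin{proof}
Filter $J$ by its powers, and then filter $J^s/J^{s+1}=\bar\gA\otimes\Sym^s(V^{\leq0})$ by the grading of the second factor. These filtrations are finite in each grading. The quotients are sums of copies of $\bar\gA$, shifted by a positive grading and a non-positive defect. So $H^{j+1}_w(J)=0$.
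\end{proof}

The quotient of $\bar\gA$ by its generators of odd grading is the Chevalley--Eilenberg complex $C^*(\mathfrak{h})$ of an ordinary Lie algebra $\mathfrak{h}$, supported in positive even gradings. Consider the following condition.
\begin{enumerate}
\item[(I$_m$)] $V^1$ vanishes in odd gradings $<m$, and $H^2(\mathfrak{h})$ vanishes in gradings $<2m$.
\end{enumerate}

\begin{lem}\label{lem:free}
If $(\mathrm{I}_m)$ holds then $H^i_n(\bar\gA)=0$ for $i\geq2$ and $n<m$, and also for $i\geq3$ and $n<2m$.
\end{lem}
\begin{proof}
A minimal presentation of $\mathfrak{h}$ has no relations in gradings $<2m$. So in those gradings $\mathfrak{h}$ agrees with a free Lie algebra, and $H^{\geq2}(\mathfrak{h})$ vanishes.

A monomial of $\bar\gA$ of grading $n<2m$ contains at most one generator of odd grading. If $n$ is even or $n<m$ then it contains none, and $\bar\gA(n)$ agrees with $C^*(\mathfrak{h})(n)$. If $n$ is odd then filter $\bar\gA(n)$ by the grading of that generator. The quotients are sums of complexes $C^*(\mathfrak{h})(n')$ with $n'<n$, with the defect shifted by 1.
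\end{proof}

\subsection{Proof of Proposition \ref{prop:rational}}
We construct minimal $\gA_m$ satisfying the axioms and (I$_m$). The vanishing line follows, since there are then finitely many generators of slope $<\lambda_m$ and they are all exterior. Condition (I$_1$) is vacuous. Given $\gA_m$ we proceed in two steps.

Suppose first that $m$ is odd. The generators in $V^1$ of grading $m$ are cycles in $\bar\gA_m$, since there are no generators of smaller odd grading. By Lemmas \ref{lem:lift} and \ref{lem:free} they lift to cycles $x_1,\ldots,x_s$ of $\gA_m$, of bidegree $(m,m-1)$. These differ from the original generators by decomposables, so may be used as generators in their place. Killing them therefore gives a cdga equivalent to the quotient $\gA':=\gA_m/(x_1,\ldots,x_s)$, which is again minimal. If $m$ is even then put $\gA':=\gA_m$. In both cases $\gA'$ has the same $\mathfrak{h}$ as $\gA_m$, and its $V^1$ vanishes in odd gradings $\leq m$.

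In particular $\gA'$ satisfies (I$_m$), and $\bar\gA'$ agrees with $C^*(\mathfrak{h})$ in grading $2m$. By Lemmas \ref{lem:lift} and \ref{lem:free}, a basis of the finite-dimensional space $H^2_{2m}(\mathfrak{h})$ lifts to cycles of $\gA'$ of bidegree $(2m,2m-2)$. These have even degree and slope $\lambda_m$, and we let $\gA_{m+1}$ be obtained by killing them.

These cycles have defect 2, so they are decomposable and $\gA_{m+1}$ is minimal. Its new generators lie in $V^1$ and have grading $2m$. They kill $H^2_{2m}(\mathfrak{h})$ and do not affect lower gradings. As $\mathfrak{h}$ is supported in even gradings, (I$_{m+1}$) holds. \qed

\section{Existence of Smith--Toda complexes over the integers}

Clearing denominators in Proposition \ref{prop:rational} gives integral complexes, which by Theorem \ref{thm:C} have the required vanishing lines away from finitely many primes. At each remaining prime we construct self-maps modulo $p$, and then lift them. Until Section \ref{sec:proofA} no commutativity beyond the $E_2$-structure is used.

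\subsection{Self-maps in positive characteristic}
Let $\bk=\bF_p$. We need a variant of the results of \cite[\S\S 5--6]{RW}. The argument follows the one given there, which in turn follows Hopkins--Smith \cite{HS}.

Let $y_1,y_2,\ldots$ be the polynomial generators of $\pi_{*,*,*}(\gG)$ of slope $<1$; the list may be finite. Order them by increasing slope $\mu_i$, and within each slope by increasing $f/n$. Let $\mathsf{W}_i$ be the class of finite $\fil\,\gR$-modules $X$ such that $y_1,\ldots,y_{i-1}$ act locally nilpotently on $\pi_{*,*,*}(C\tau\otimes X)$. Let $\mathsf{C}_i$ be the class of retracts of the $\gR$-modules $\colim X$ with $X\in\mathsf{W}_i$.

\begin{prop}\label{prop:modp}
Let $\gM$ be a finite $\gR$-module, and let $\lambda<1$.
\begin{enumerate}[(i)]
\item If $\gM\in\mathsf{C}_i$, and $\mu_j\geq\lambda$ for all $j\geq i$, then $\gM$ has a slope $\lambda$ vanishing line.
\item If $\gM\in\mathsf{C}_i$ and $y_i$ exists, then $\gM$ has a self-map $\psi$ of even degree, positive grading, and slope $\mu_i$, such that $[\psi,-]$ is locally nilpotent on $\pi_{*,*}(\End_\gR(\gM))$, and $\gM/\psi^a\in\mathsf{C}_{i+1}$ for all $a\geq1$.
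\item If $\gM$ has a slope $\lambda$ vanishing line, and $\mu_j<\lambda$ for all $j<i$, then $\gM\in\mathsf{C}_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X\in\mathsf{W}_i$ and $Y:=\End_{\fil\,\gR}(X)$. Both are complete. By Section \ref{sec:localcoh} and compactness, their associated gradeds lie in the thick subcategory generated by the shifts of $\gK:=\gK_{(y_1,\ldots,y_{i-1})}$. The homotopy of $\gK$ has as a basis the monomials in the remaining generators.

In (i), the remaining generators of slope $<\lambda$ are exterior and finite in number. So $\gK$ has a slope $\lambda$ vanishing line, and hence so do $X$ and $\colim X$.

For (ii), let $y_i$ have tridegree $(n_i,d_i,f_i)$, and put $t(n,d,f):=f-\frac{f_i}{n_i}n$. By a \emph{line} we mean the set of tridegrees with a fixed value of $d-\mu_in$. We claim that $t$ is bounded below on the part of $\pi_{*,*,*}(\gK)$ lying on any one line. There are finitely many exterior generators of slope $\leq\mu_i$. The remaining polynomial generators of slope $\mu_i$ have $t\geq0$. All other generators have slopes bounded away from $\mu_i$, so on a given line their total grading is bounded, and hence so is their total filtration. This proves the claim. The property passes to thick subcategories, so it holds for $C\tau\otimes Y$, and then by completeness for $Y$.

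The image of $y_i$ is central in $\pi_{*,*,*}(C\tau\otimes Y)$. By the Leibniz rule its $p^j$-th power survives the first $j$ differentials of the spectral sequence of $Y$. That is, its image under the connecting map to $\pi_{*,*,*}(Y)$ is of the form $\tau^jz$. Here $z$ lies on the line $d-\mu_in=-1$ and has $t(z)=-j-1$, so $z=0$ for $j$ large. Thus a power of $y_i$ lifts to a class $\phi\in\pi_{*,*,*}(Y)$. After squaring we may suppose that $\phi$ has even degree. Clearly $X/\phi^a\in\mathsf{W}_{i+1}$ for all $a\geq1$.

As $\phi$ is central modulo $\tau$, for homogeneous $z\in\pi_{*,*,*}(Y)$ we have $[\phi,-]^j(z)=\tau^jz_j$. The class $z_j$ lies on the same line as $z$, and $t(z_j)=t(z)-j$. So $[\phi,-]$ is locally nilpotent on $\pi_{*,*,*}(Y)$, and hence on $\pi_{*,*}(\End_\gR(\colim X))$. Now let $\gM$ be a retract of $\colim X$. Since $[\phi^{p^j},-]=[\phi,-]^{p^j}$, some $\phi^{p^j}$ commutes with the idempotent defining $\gM$. Its restriction to $\gM$ is the required $\psi$.

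For (iii), a finite cell module lifts to a finite filtered one, by placing successive cells in high enough filtration. So $\mathsf{C}_1$ contains all finite modules. If $\gM\in\mathsf{C}_j$ with $j<i$, then the map $\psi$ of (ii) has slope $<\lambda$ and so is nilpotent. Thus $\gM$ is a retract of some $\gM/\psi^a$, and lies in $\mathsf{C}_{j+1}$.
\end{proof}

\subsection{Lifting self-maps}
Now let $\bk=\bZ$.

\begin{prop}\label{prop:integral}
Let $\gM$ be a finite $\gR$-module with a slope $\lambda_m$ vanishing line, such that $\gM_\bQ$ has a slope $\lambda_{m+1}$ vanishing line. Then there is an iterated cofibre $\gM/(\alpha_1,\ldots,\alpha_s)$ with a slope $\lambda_{m+1}$ vanishing line, where each $\alpha_j$ is a self-map of positive grading and slope $\lambda_m$ which is rationally null.
\end{prop}
\begin{proof}
By Theorem \ref{thm:C} (ii), $\gM_{\bF_p}$ has a slope $\lambda_{m+1}$ vanishing line for all but finitely many $p$. Passing to the cofibre of a self-map preserves the hypotheses, and also preserves any vanishing line over any field. By Theorem \ref{thm:C} (iii) it therefore suffices to achieve a slope $\lambda_{m+1}$ vanishing line modulo a single prime $p$.

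Apply Proposition \ref{prop:modp} to $\gR_{\bF_p}$, and let $y_i,\ldots,y_{i'}$ be the terms of slope $\lambda_m$ in the list. If there are none then we are done by parts (iii) and (i). Otherwise $\gM_{\bF_p}\in\mathsf{C}_i$ by part (iii), and part (ii) provides a self-map $\psi$. We show that some $\psi^a$ lifts to a rationally null self-map $\alpha$ of $\gM$. Then $(\gM/\alpha)_{\bF_p}\in\mathsf{C}_{i+1}$. Repeating this we reach $\mathsf{C}_{i'+1}$, and part (i) finishes the proof.

Let $\gE:=\End_\gR(\gM)$, so that $\psi\in\pi_{*,*}(\gE_{\bF_p})$. This is a finite $\gR$-module whose rationalisation has a slope $\lambda_{m+1}$ vanishing line. By Theorem \ref{thm:C} (ii) there is an integer $e\neq0$ such that
\begin{equation}\label{eq:exponent}
e\cdot\pi_{n,d}(\gE)=0=e\cdot\pi_{n,d-1}(\gE)\quad\text{for } d=\lambda_mn \text{ and } n\gg0.
\end{equation}

The mod $p$ Bockstein spectral sequence of $\gE$ is multiplicative. Suppose that $\chi=\psi^{p^b}$ survives to the $r$-th page, and that $d^r(\chi)$ is represented by $z\in\pi_{*,*}(\gE_{\bF_p})$. Then $d^r(\chi^{p^j})$ is represented by
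\[\sum_{u=0}^{p^j-1}\chi^u\,z\,\chi^{p^j-1-u}=[\chi,-]^{p^j-1}(z),\]
which vanishes for $j$ large. So for each $r$, all sufficiently high $p$-th powers $\psi^a$ survive the first $r$ differentials.

This means that the integral Bockstein of $\psi^a$, a $p$-torsion element of $\pi_{n,d-1}(\gE)$, is divisible by $p^r$. Take $r$ to be the $p$-adic valuation of $e$, and take $a$ large. Then this element is zero by \eqref{eq:exponent}. So $\psi^a$ lifts to a class $\alpha\in\pi_{n,d}(\gE)$, which is torsion by \eqref{eq:exponent}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{sec:proofA}
It remains to treat $\bk=\bZ$. Apply Proposition \ref{prop:rational} to a cdga $\gA\simeq\gR_\bQ$. We construct Smith--Toda complexes $\gM_m$ such that $\gM_m$ has a slope $\lambda_m$ vanishing line and $(\gM_m)_\bQ$ is a finite sum of shifts of $\gA_m$. We start with $\gM_1=\gR$.

Given $\gM_m$, consider the first cycle which is killed in passing from $\gA_m$ to $\gA_{m+1}$. It acts diagonally on $(\gM_m)_\bQ$. As $\gM_m$ is finite, a non-zero multiple of this self-map is defined on $\gM_m$, and we take its cofibre. Treating the remaining cycles in turn gives a Smith--Toda complex $\gM'$ which has a slope $\lambda_m$ vanishing line, and whose rationalisation is a finite sum of shifts of $\gA_{m+1}$.

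Let $\gM_{m+1}$ be the result of applying Proposition \ref{prop:integral} to $\gM'$. It has a slope $\lambda_{m+1}$ vanishing line. The self-maps used are rationally null, so $(\gM_{m+1})_\bQ$ is again a finite sum of shifts of $\gA_{m+1}$.

Every self-map used in passing from $\gM_m$ to $\gM_{m+1}$ has slope $\lambda_m$. The required complex is therefore $\gM_m$, for the least $m$ with $\lambda_m\geq\lambda$. \qed

\begin{cor}\label{cor:telescope}
Under the hypotheses of Theorem \ref{thm:A}, for each $\lambda<1$ the functor $L_\lambda$ is localisation away from the shifts of the complex $\gR/(\alpha_1,\ldots,\alpha_r)$. In particular it agrees with the localisation $L_\lambda^f$ away from the finite modules with a slope $\lambda$ vanishing line.
\end{cor}
\begin{proof}
Let $\gN$ have a slope $\lambda$ vanishing line. Then so does $\gN_i:=\gN\otimes_\gR\gR/(\alpha_1,\ldots,\alpha_i)$. As $\alpha_{i+1}$ has slope $<\lambda$ we have $\alpha_{i+1}^{-1}\gN_i\simeq0$, so $\gN_i$ lies in the localising subcategory generated by the shifts of $\gN_{i+1}$. Hence $\gN$ lies in that generated by the shifts of $\gN_r$, and so in that generated by the shifts of $\gR/(\alpha_1,\ldots,\alpha_r)$.
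\end{proof}

\end{document}
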